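\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title[Normal Subgroups of Commensurators]{Normal Subgroups of Commensurators\\ via the Maximum Principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short, self-contained proof of the Creutz--Shalom normal subgroup theorem for dense commensurators of lattices. It rests on the maximum principle for one averaging operator, and uses neither amenability nor property (T). The proof applies to every lattice in a compactly generated group, so the finite generation and square integrability hypotheses of the original theorem can be dropped.
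\end{abstract}

\maketitle

\section{Introduction}

Margulis proved that a quotient of a higher rank lattice by an infinite normal subgroup is finite by showing that it is both amenable and Kazhdan \cite{Ma91}. Bader and Shalom \cite{BS06} carried out this plan for lattices in products of locally compact groups, and Creutz and Shalom \cite{CS14} did so for dense commensurators. In \cite{CS14}, amenability comes from Poisson boundaries and a factor theorem for contractive actions. Property (T) comes from Shalom's work on reduced cohomology \cite{Sh00} and the superrigidity theorem of Gelander, Karlsson and Margulis \cite{GKM08}, and requires the lattice to be finitely generated and square integrable.

This paper replaces both parts by one elementary argument, which works for any lattice. Recall that $\Lambda$ \emph{commensurates} $\Gamma$ if $\Gamma\cap\lambda\Gamma\lambda^{-1}$ has finite index in $\Gamma$ for all $\lambda\in\Lambda$. A \emph{compact extension of an abelian group} is a group having a closed, cocompact, abelian normal subgroup.

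\begin{theorem}[Theorem \ref{T:nst} and Proposition \ref{P:bijection}]\label{T:main}
Let $\Gamma$ be a lattice in a compactly generated, second countable, locally compact group $G$, and let $\Lambda$ be a dense subgroup of $G$ containing and commensurating $\Gamma$. Assume that $G$ is not a compact extension of an abelian group. The following are equivalent.
\begin{enumerate}[{\normalfont (a)}]
\item $\Lambda\cap L$ is finite for each closed normal subgroup $L$ of $G$ that is not cocompact.
\item $[\Gamma:\Gamma\cap N]<\infty$ for each infinite normal subgroup $N$ of $\Lambda$.
\end{enumerate}
Suppose that they hold. Let $\varphi:\Lambda\to H$ be a homomorphism with dense image in a totally disconnected locally compact group, such that $K=\overline{\varphi(\Gamma)}$ is compact and open and $\Gamma=\varphi^{-1}(K)$. Then $N\mapsto\overline{\varphi(N)}$ identifies the infinite normal subgroups of $\Lambda$, up to commensurability, with the open normal subgroups of $H$, up to commensurability.
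\end{theorem}

For $\Gamma$ cocompact, or finitely generated and square integrable, this is \cite[Theorem 1.1]{CS14}. We have not found the statement for arbitrary lattices in the literature. It covers, for instance, the classical example $\SL_2(\Z)<\SL_2(\Z[1/p])<\SL_2(\R)$, where square integrability fails, and also lattices that are not finitely generated.

\subsection{Dense Commensurators}

For the full commensurator of a cocompact lattice in the automorphism group of a regular tree, conclusion (b) also follows from \cite[Proposition 5.1]{LMZ94} or \cite[Theorem A.1]{Ca20}. Le Boudec \cite{LB26} recently showed that this commensurator has an infinite abelian quotient, so $N$ need not have finite index in $\Lambda$. Creutz and Peterson \cite{CP13a,CP13b} extended the methods of \cite{CS14} to stabilizers and characters, under further hypotheses.

\subsection{Lattices in Products}

As in \cite{CS14}, the theorem has a consequence for products. The lattice below is not assumed to be cocompact or integrable.

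\begin{corollary}\label{C:products}
Let $G$ be as in Theorem \ref{T:main}, let $H$ be totally disconnected and locally compact, and let $\Lambda<G\times H$ be a lattice whose projections to both factors are dense. Suppose that $\Lambda\cap H$ is finite, that $\pr_G(\Lambda)$ satisfies {\normalfont (a)}, and that all open normal subgroups of $H$ have finite index. Then all infinite normal subgroups of $\Lambda$ have finite index.
\end{corollary}

\subsection{On the Approach}

Put $D=\Gamma\cap N$. The argument starts from the observation that each $n\in N$ commutes, modulo $D$, with a finite index subgroup of $\Gamma$. For a function $u$ on $G/D$, the difference $u(gn)-u(g)$ can therefore be handled as if $n$ were central. If $u$ has constant Laplacian, these differences are harmonic. We choose $u$ in a compact family so that they are as large as possible, and the maximum principle makes them constant. Then $u$ is invariant under a cocompact group of commutators, and so is itself constant. On the other hand, if $G/D$ had infinite volume, we could produce a nonconstant member of the family by solving $\Delta u=1$ approximately and rescaling. The cusps of $G/\Gamma$ are controlled by the finiteness of a mean hitting time, which holds for every lattice.

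Several ideas are borrowed. The reduction to the case where $\overline{[N,N]}$ is cocompact, and the deductions in Sections \ref{S:bijection} and \ref{S:products}, follow \cite{CS14}; we prove them again in full. Recurrence of a random walk on $G/\Gamma$ is used there too. Comparing a harmonic function with its central translates goes back to Choquet and Deny \cite{CD60}, Margulis \cite{Ma66}, and Lyons and Sullivan \cite{LS84}. Rescaling almost harmonic functions is the usual way to construct Lipschitz harmonic functions on infinite groups \cite{Kl10}, \cite[Proposition 6.3]{ST10}. Lemma \ref{L:hitting} is Dynkin's formula combined with Kac's estimate for return times \cite{Ka47}; hitting measures of this kind underlie the discretizations in \cite{LS84,De26}. Finally, Bader, Gelander and Levit \cite{BGL24} exploit compact abelianization by taking differences, in their substitute for the property (T) part of Margulis' proof.

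\section{Harmonic Functions}\label{S:harmonic}

From now on $G$ is a compactly generated, second countable, locally compact group containing a lattice. In particular $G$ is unimodular. Fix a compact symmetric generating set $E\ni e$, and a continuous, compactly supported probability density $p$ on $G$ that is positive on $E$. For a locally bounded Borel function $f$ on $G$, put
\[
Pf(g)=\int_G p(x)f(xg)\,dx=\int_G p(xg^{-1})f(x)\,dx,\qquad \Delta f=f-Pf .
\]
We call $f$ \textbf{harmonic} if $\Delta f=0$. The operator $P$ commutes with right translations. For a discrete subgroup $D$, we identify functions on $G/D$ with right $D$-invariant functions on $G$. By Fubini's theorem, $P$ preserves integrals with respect to the invariant measure on $G/D$. The space $C(G)$ of continuous real functions carries the metrizable topology of locally uniform convergence.

\subsection{The Maximum Principle}

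The following facts are standard.

\begin{lemma}\label{L:basic}\leavevmode
\begin{enumerate}[{\normalfont (i)}]
\item $P$ is continuous on $C(G)$, and maps locally uniformly bounded sets to relatively compact sets.
\item For each compact $Q\subset G$ there are $m$ and $C$ such that $Pf(g)\le C\,P^mf(h)$ for all $f\ge0$ and all $g,h\in Q$.
\item If $f\in C(G)$ attains its maximum and its minimum, and $\Delta f$ is constant, then $f$ is constant.
\item If $V:G\to\R^d$ is continuous and harmonic, and its Euclidean norm $|V|$ attains its maximum, then $V$ is constant.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from the second formula for $P$ and the Arzel\`a--Ascoli theorem. The operator $P^m$ is given by the convolution power $p_m$ of $p$, and the open sets $\{p_m>0\}$ increase to $G$. For large $m$ and $C$ we therefore have $p(xg^{-1})\le Cp_m(xh^{-1})$ for all $x\in G$ and $g,h\in Q$, which gives (ii).

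A continuous harmonic $f$ with a maximum at $h$ is constant, because $f(h)=P^mf(h)$ forces $f(xh)=f(h)$ whenever $p_m(x)>0$. In (iii), the constant $\Delta f$ is nonnegative at a maximum and nonpositive at a minimum, so $f$ is harmonic and this applies. In (iv), let $|V|$ be maximal at $h$. Then $\langle V,V(h)\rangle$ is maximal at $h$, hence is identically $|V(h)|^2$. Since $|V|\le|V(h)|$, we get $V\equiv V(h)$.
\end{proof}

\subsection{Returning from the Cusps}

The next lemma recovers a bounded function from its Laplacian and its values over a small part of $G/\Gamma_0$. The resulting estimates do not depend on the bound for the function. When $\Gamma_0$ is cocompact one can choose $U$ with $\Omega=G$, and the lemma is then trivial.

\begin{lemma}\label{L:hitting}
Let $\Gamma_0<G$ be a lattice, let $U\subset G$ be nonempty, open and relatively compact, and put $\Omega=U\Gamma_0$. There are finite positive measures $\nu_g$ on $G$, for $g\in G$, such that $g\mapsto\nu_g(G)$ is locally bounded, $\nu_g(\Omega)=1$, and every bounded Borel function $v$ satisfies
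\begin{equation}\label{E:dynkin}
v(g)=\int_\Omega v\,d\nu_g+\int_{G\setminus\Omega}\Delta v\,d\nu_g .
\end{equation}
\end{lemma}

\begin{proof}
Put $Rf=\one_{G\setminus\Omega}\cdot Pf$ and $\nu_g(B)=\sum_{j\ge0}(R^j\one_B)(g)$. (This is the expected number of visits to $B$ by the random walk from $g$, up to and including its first visit to $\Omega$.)

Fix $J\ge1$ and let $\tau=\sum_{j=1}^JR^j1$. This is a bounded nonnegative function on $Y=G/\Gamma_0$. It vanishes on $\Omega$, and $\tau\le R(1+\tau)\le1+P\tau$. Given a compact set $Q\supset U$, take $m$ and $C$ from Lemma \ref{L:basic}(ii). By iteration, $\tau-P^m\tau\le m$. Give $Y$ its invariant probability measure, and view $\Omega$ as a subset of $Y$. Since $\tau$ and $P^m\tau$ have the same integral,
\[
\int_\Omega P^m\tau=\int_{Y\setminus\Omega}(\tau-P^m\tau)\le m .
\]
Hence $P^m\tau(h)\le m/\vol(\Omega)$ for some $h\in U$, and so $\tau\le1+P\tau\le1+Cm/\vol(\Omega)$ on $Q$. This bound is independent of $J$, so $\nu_g(G)$ is locally bounded.

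In particular $R^J1\to0$ pointwise, and hence $R^Jv\to0$ for bounded $v$. Thus $v=\sum_{j\ge0}R^j(v-Rv)$. This is \eqref{E:dynkin}, because $v-Rv$ equals $v$ on $\Omega$ and $\Delta v$ off $\Omega$. Taking $v=1$ gives $\nu_g(\Omega)=1$.
\end{proof}

\section{Proof of the Main Theorem}

\begin{theorem}\label{T:nst}
Under the hypotheses of Theorem \ref{T:main}, conditions {\normalfont (a)} and {\normalfont (b)} are equivalent.
\end{theorem}

We first deduce this from the following statement, which is proved in Sections \ref{S:liouville} and \ref{S:volume}.

\begin{proposition}[The Reduction Step]\label{P:reduction}
Let $\Gamma<G$ be a lattice, and let $N<G$ be a subgroup that is normalized by $\Gamma$ and commensurates $\Gamma$. If $\overline{[N,N]}$ is cocompact in $G$, then $[\Gamma:\Gamma\cap N]<\infty$.
\end{proposition}

Both the deduction and the proof use a familiar consequence of compact generation.

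\begin{lemma}\label{L:generation}
If a subgroup $L<G$ has cocompact closure, then $G=U\langle T\rangle$ for some relatively compact open set $U\ni e$ and some finite set $T\subset L$.
\end{lemma}

\begin{proof}
Choose such a $U$ with $G=U\overline L$. As $U$ is open, $G=UL$. By compactness, $E\overline U\subset UT$ for a finite $T\subset L$. Then $U\langle T\rangle$ is stable under left multiplication by $E$, so it equals $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:nst} assuming Proposition \ref{P:reduction}]
Assume (a). The closure of any infinite normal subgroup of $\Lambda$ is normal in $G$, hence cocompact. Let $N$ be such a subgroup. Since $[N,N]$ is normal in $\Lambda$, Proposition \ref{P:reduction} gives (b) once we know that $[N,N]$ is infinite.

Suppose it is finite, and let $L=\overline N$. By continuity the commutator map on $L\times L$ takes finitely many values, so it is locally constant. By Lemma \ref{L:generation}, $L$ is generated by the compact set $Q=(\overline U\cap L)\cup T$. Some neighborhood of $e$ in $L$ commutes with all of $Q$, so the center $Z$ of $L$ is open in $L$. Thus $L$ is generated by $Z$ and finitely many elements. Each of these has finitely many conjugates in $L$, and $Z$ is the intersection of their centralizers, so $[L:Z]<\infty$. Then $Z$ is a closed, cocompact, abelian normal subgroup of $G$, contrary to hypothesis.

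Conversely, assume (b), and let $L$ be a closed normal subgroup of $G$ with $\Lambda\cap L$ infinite. Then $\Gamma\cap L$ has finite index in $\Gamma$, so it is a lattice. The finite invariant measure on $G/(\Gamma\cap L)$ projects to a finite Haar measure on $G/L$, and so $G/L$ is compact.
\end{proof}

\subsection{A Liouville Theorem}\label{S:liouville}

Let $\Gamma$ and $N$ be as in Proposition \ref{P:reduction}. Apply Lemma \ref{L:generation} to $[N,N]$, and write the elements of $T$ as products of commutators. We obtain a relatively compact open set $U\ni e$ and a finite symmetric set $S\subset N$, containing $e$, such that $M=\langle S\rangle$ satisfies
\begin{equation}\label{E:cocompact}
G=U\,[M,M].
\end{equation}
Put
\[
D=\Gamma\cap N,\qquad \Gamma_0=\bigcap_{n\in S}n\Gamma n^{-1},\qquad \Omega=U\Gamma_0,\qquad A=\overline US .
\]
The group $\Gamma_0$ has finite index in $\Gamma$ and normalizes $D$. For $n\in S$ and $\gamma\in\Gamma_0$, the commutator $\gamma^{-1}n^{-1}\gamma n$ lies in both $\Gamma$ and $N$. Hence every function $u$ on $G/D$ satisfies
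\begin{equation}\label{E:central}
u(g\gamma n)=u(gn\gamma)\qquad(g\in G,\ n\in S,\ \gamma\in\Gamma_0).
\end{equation}

For $n\in M$ and $\gamma\in\Gamma_0$, write
\begin{gather*}
\delta_nu(g)=u(gn)-u(g),\qquad u^\gamma(g)=u(g\gamma)-u(\gamma),\\
\|u\|=\sup_{\gamma\in\Gamma_0}\ \sup_{a,b\in A}|u(a\gamma)-u(b\gamma)| .
\end{gather*}
Each $\delta_n$ commutes with $\Delta$, and
\begin{equation}\label{E:cocycle}
\delta_{nn'}u(g)=\delta_nu(g)+\delta_{n'}u(gn).
\end{equation}
Let $\cB$ be the space of bounded continuous real functions on $G/D$, and let
\[
\cF=\{u\in\cB:\ u(e)=0,\ \|u\|\le1,\ |\Delta u|\le1\}\subset C(G).
\]
The set $\cF$ is stable under $u\mapsto u^\gamma$ for all $\gamma\in\Gamma_0$.

\begin{proposition}\label{P:liouville}
If $u_k\in\cF$ and $\Delta u_k$ converges locally uniformly to a constant $c$, then $u_k\to0$ locally uniformly. In particular $c=0$.
\end{proposition}

\begin{proof}
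\emph{Compactness.} Let $u\in\cF$ and $n\in S$. For $a\in U$ and $\gamma\in\Gamma_0$, identity \eqref{E:central} gives $\delta_nu(a\gamma)=u(an\gamma)-u(a\gamma)$. Therefore
\begin{equation}\label{E:bounds}
|\delta_nu|\le1\ \text{ on }\Omega,\qquad |\Delta\delta_nu|\le2\ \text{ on }G .
\end{equation}
As $\delta_nu$ is bounded, Lemma \ref{L:hitting} gives $|\delta_nu(g)|\le2\nu_g(G)$. By \eqref{E:cocycle}, the family $\delta_n\cF$ is then locally uniformly bounded for each $n\in M$. Since $|u|\le1$ on $U$ for $u\in\cF$, the family $\cF$ is uniformly bounded on each of the open sets $Un$, $n\in M$. These cover $G$, so $\cF$ is locally uniformly bounded.

Let $\overline\cF$ be the closure of $\cF$ in $C(G)$, and put
\[
\cL=\{u\in\overline\cF:\ \Delta u\text{ is constant}\}.
\]
This set contains $0$, is closed, and is stable under $u\mapsto u^\gamma$. By Lemma \ref{L:basic}(i) and the formula $u=Pu+\Delta u$, it is compact. For the same reason the sequence $(u_k)$ is relatively compact, and its limit points lie in $\cL$. So it suffices to prove that $\cL=\{0\}$.

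\smallskip
\emph{The differences are largest on $\Omega$.} For $u\in\cL$, consider the harmonic map
\[
Vu=(\delta_nu)_{n\in S}:G\to\R^S .
\]
Write $u=\lim w_j$ with $w_j\in\cF$, and apply \eqref{E:dynkin} to $\delta_nw_j$. Pointwise, $\delta_nw_j\to\delta_nu$ and $\Delta\delta_nw_j\to0$. By \eqref{E:bounds} and dominated convergence,
\begin{equation}\label{E:mean}
Vu(g)=\int_\Omega Vu\,d\nu_g,\qquad\text{and hence}\qquad \sup_G|Vu|=\sup_\Omega|Vu| .
\end{equation}

\smallskip
\emph{The extremal function.} Let $\rho$ be the maximum of $|Vu(a)|$ on the compact set $\cL\times\overline U$, attained at $(u_0,a_0)$. For $u\in\cL$, $a\in U$ and $\gamma\in\Gamma_0$, identity \eqref{E:central} gives $Vu(a\gamma)=V(u^\gamma)(a)$. Thus $|Vu|\le\rho$ on $\Omega$, and by \eqref{E:mean} on all of $G$.

In particular $|Vu_0|$ has a global maximum at $a_0$, so $Vu_0$ is constant by Lemma \ref{L:basic}(iv). By \eqref{E:cocycle}, $\delta_nu_0$ is then constant for all $n\in M$, and $n\mapsto\delta_nu_0$ is a homomorphism $M\to\R$. Hence $u_0$ is right $[M,M]$-invariant. By \eqref{E:cocompact} it attains its maximum and minimum, so it is constant by Lemma \ref{L:basic}(iii). It follows that $\rho=0$. Now every $u\in\cL$ is right $M$-invariant, hence constant for the same reason, and $u(e)=0$.
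\end{proof}

\subsection{Finiteness of the Volume}\label{S:volume}

\begin{proof}[Proof of Proposition \ref{P:reduction}]
Suppose that $[\Gamma:D]=\infty$, so that $X=G/D$ has infinite volume. For $\psi\in C_c(X)$ with $0\le\psi\le1$, put
\[
r_t=\frac1t\sum_{j=0}^{t-1}P^j\psi .
\]
Then $0\le r_t\le1$ and $|\Delta r_t|\le1/t$. By Proposition \ref{P:liouville}, $r_t-r_t(e)\to0$ locally uniformly. Since $\int_Xr_t=\int_X\psi$ and $X$ has compact subsets of arbitrarily large volume, it follows that $r_t\to0$ locally uniformly. Moreover $\psi-r_t\in\Delta\cB$, because $\psi-P^j\psi=\Delta\sum_{i<j}P^i\psi$.

Taking $\psi$ equal to $1$ on larger and larger compact sets, and $t$ large in terms of $\psi$, we obtain $u_k\in\cB$ with
\[
u_k(e)=0,\qquad|\Delta u_k|\le1,\qquad\Delta u_k\to1\ \text{ locally uniformly.}
\]
If the numbers $\ell_k=\|u_k\|$ are bounded by some $\ell\ge1$, the functions $u_k/\ell\in\cF$ contradict Proposition \ref{P:liouville}, since $c=1/\ell\neq0$. Otherwise we may assume that $1\le\ell_k\to\infty$. Choose $\gamma_k\in\Gamma_0$ such that the oscillation of $u_k$ on $A\gamma_k$ exceeds $\ell_k/2$. The functions $u_k^{\gamma_k}/\ell_k$ belong to $\cF$, their Laplacians tend to $0$ uniformly, and their oscillations on the compact set $A$ exceed $1/2$. This again contradicts Proposition \ref{P:liouville}.
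\end{proof}

\section{The Bijection of Commensurability Classes}\label{S:bijection}

In Theorem \ref{T:main} the group $G$ is not compact, so $\Gamma$ is infinite. Under (b), a normal subgroup $N$ of $\Lambda$ is therefore infinite exactly when $[\Gamma:\Gamma\cap N]<\infty$. The next statement thus completes the proof of that theorem.

\begin{proposition}\label{P:bijection}
Let $\Gamma<\Lambda$ be groups, and let $\varphi:\Lambda\to H$ be a homomorphism with dense image in a locally compact group. Suppose that $K=\overline{\varphi(\Gamma)}$ is compact and open, and that $\Gamma=\varphi^{-1}(K)$. The maps $\Phi(N)=\overline{\varphi(N)}$ and $\Psi(O)=\varphi^{-1}(O)$ induce mutually inverse bijections between the commensurability classes of normal subgroups $N$ of $\Lambda$ with $[\Gamma:\Gamma\cap N]<\infty$ and those of open normal subgroups $O$ of $H$.
\end{proposition}

\begin{proof}
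The group $\Phi(N)$ is normal by density. It is open because it contains $\overline{\varphi(\Gamma\cap N)}$, a closed subgroup of finite index in $K$. The group $\Psi(O)$ is normal, and meets $\Gamma$ in a subgroup of finite index because $[K:K\cap O]<\infty$. Both families are closed under finite intersections, and both maps preserve finite index inclusions. So they descend to commensurability classes.

Since $O$ is open and closed and $\varphi(\Lambda)$ is dense, $\Phi(\Psi(O))=O$. Since $K$ is open, $\Phi(N)\subset\varphi(N)K$, and therefore $N\subset\Psi(\Phi(N))\subset N\Gamma$. As $[N\Gamma:N]=[\Gamma:\Gamma\cap N]$ is finite, $\Psi(\Phi(N))$ is commensurable with $N$.
\end{proof}

\section{Lattices in Products}\label{S:products}

\begin{proof}[Proof of Corollary \ref{C:products}]
Choose a compact open subgroup $K<H$, and let $\Gamma=\Lambda\cap(G\times K)$. This is a lattice in $G\times K$ commensurated by $\Lambda$, so $\pr_G(\Gamma)$ is a lattice in $G$ commensurated by $\pr_G(\Lambda)$. Let $N$ be an infinite normal subgroup of $\Lambda$. The kernel $\Lambda\cap H$ of $\pr_G|_\Lambda$ is finite. Hence $\pr_G(N)$ is infinite, and Theorem \ref{T:nst} implies that $[\Gamma:\Gamma\cap N]<\infty$. Now apply Proposition \ref{P:bijection} to $\varphi=\pr_H$. The open normal subgroups of $H$ form a single commensurability class, so $N$ is commensurable with $\Lambda$.
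\end{proof}

\end{document}
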